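\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tO}{\tilde{O}}
\DeclareMathOperator{\dv}{div}

\title{A polynomial time approximation scheme for capacitated VRP with many depots and limited fleets in the Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial time approximation scheme (PTAS) for capacitated vehicle routing in the Euclidean plane with any number of depots, each with its own fleet size, opening cost and cost per vehicle. The vehicle capacity $c$ is arbitrary, every vehicle returns to its own depot, and no capacity or fleet size is exceeded. For unrestricted $c$, a PTAS was known for a single depot. Our algorithm also yields a PTAS for multi-path TSP and ordered TSP in the plane, with any number of terminals.

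With many depots, tours of logarithmically many length scales compete for the same clients, and there may be no spare vehicle to absorb rounding errors. We merge tours of different scales in stages, so that a state of the dynamic program fits in $O(\log n)$ bits. We then restore the capacities exactly by exchanging clients between tours, one level at a time.
\end{abstract}

\section{Introduction}

In the capacitated vehicle routing problem (CVRP) of Dantzig and Ramser~\cite{DR}, vehicles of capacity $c$ leave from a depot and must serve a set of clients at minimum total distance. For clients in the plane, the search for a PTAS took forty years. Haimovich and Rinnooy Kan~\cite{HR}, Asano et al.~\cite{AKTT} and Adamaszek et al.~\cite{ACL} gave schemes for increasingly large ranges of $c$. For arbitrary $c$, Das and Mathieu~\cite{DM} found a quasi polynomial scheme, which Jayaprakash and Salavatipour~\cite{JS} made faster. Sitters~\cite{S} reached time $n^{f(\eps)\log\log n}$ through a reduction to the $m$-paths problem. Very recently, Friggstad, Grandoni, Mousavi, Ren and Salavatipour~\cite{FGMRS} obtained a PTAS.

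That problem has one depot and an unlimited fleet. In distribution planning there are usually many depots with a few vehicles each, and the choice of depots is often part of the problem, which is then called location routing. These versions have mostly been studied in general metrics. For unlimited fleets, Li and Simchi-Levi~\cite{LS} gave the first constant factor, and Friggstad and M\"omke~\cite{FM} reached $3.9365$. With opening costs, the known ratios are slightly above $4$~\cite{HKM,ZXW}.

Limited fleets are harder. Lai et al.~\cite{LXXD} and Zhao et al.~\cite{ZSX} obtain constant factors in time exponential in the number of depots. Carrasco Heine et al.~\cite{CDM} obtain a constant factor by exceeding depot capacities. Very recently, Zhao and Xiao~\cite{ZX} gave a constant factor for a related network design problem with hard capacities and applied it to this setting.

In the plane, Cardon et al.~\cite{CDESSS} gave an approximation scheme for few depots and small $c$. We know of no PTAS for the case that both the number of depots and $c$ are unrestricted, even with unlimited fleets and no opening costs.

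\paragraph*{Model and results}
An instance of the \emph{multi-depot CVRP} consists of clients and depots in the plane, $n$ points in total, and an integer capacity $c\le n$. Points may coincide. Each depot $i$ has a nondecreasing function $f_i:\{0,\dots,n\}\to\mathbb{Q}_{\ge0}\cup\{\infty\}$ with $f_i(0)=0$. A solution is a set of closed tours. Each tour belongs to one depot, passes through it and serves at most $c$ clients, and every client is served. If $m_i$ tours belong to depot $i$, the cost is the total length plus $\sum_i f_i(m_i)$. The functions $f_i$ express opening costs, vehicle costs and, through the value $\infty$, hard fleet sizes.

\begin{theorem}\label{thm:main}
There is a deterministic PTAS for the multi-depot CVRP in the Euclidean plane, for any capacity, any number of depots and any depot cost functions.
\end{theorem}

Special cases are the classical CVRP, the multi-depot TSP, capacitated location routing in the sense of~\cite{HKM} with unit demands and, for $c=1$, facility location with hard capacities.

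In the \emph{multi-path TSP} we are given points and pairs $(a_j,b_j)$, and we want paths from $a_j$ to $b_j$ of minimum total length that together visit all points. This is the $m$-paths problem of~\cite{S} with arbitrary pairs in place of a single pair. The \emph{ordered TSP} is the case in which the pairs form a cycle. See~\cite{BFMS,AMN,AR} for general metrics.

\begin{theorem}\label{thm:paths}
There is a deterministic PTAS for the multi-path TSP, and hence for the ordered TSP, in the Euclidean plane, for any number of pairs.
\end{theorem}

Constants in $O(\cdot)$ are absolute, and those in $\tO(\cdot)$ depend on $\eps$. The exponent of the running time grows very fast with $1/\eps$, so the results are of theoretical interest only. The proof does not use~\cite{FGMRS}, and we claim nothing new for a single depot.

\subsection{Outline of the algorithm and proof}

We use a dissection with portals, as Arora~\cite{A} does, and two ideas of Sitters~\cite{S}. First, tours that follow the same coarse route form a \emph{class}. Only the total load of a class matters, since its tours can swap segments. Second, many paths with common ends form a \emph{flow}, whose values at the portals may be rounded and repaired later. Following one flow through $k$ levels takes about $k/\eps$ bits per cell. So we can follow $\tO(1)$ flows through all $L=\Theta(\log n)$ levels. This is enough for one depot, where all tours can be assumed to have about the same length. With many depots and limited fleets there are three further obstacles.

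\emph{Many scales.} A cell may be crossed by tours of $L$ different scales. We therefore follow a flow for only a limited number of levels. Then its paths are pooled with those of other flows and treated as \emph{pieces} of tours, which form new classes. The old flow only orders a number of pieces from each new class. This is repeated in stages. From one stage to the next, flows live longer and fewer of them are alive at once. We choose the lifetimes so that both the errors and the numbers of bits form convergent series.

\emph{No spare vehicle.} We cannot afford an exact load for every flow, and if the fleet is tight we cannot afford to lose any capacity either. We round the loads but keep their total in each cell exact. The errors then become small debts between tours that pass through a common cell. One linear program per level settles these debts cheaply.

\emph{Short tours on long cuts.} A short tour that crosses the boundary of a large cell cannot be cut in two, since that needs a second vehicle. Such tours are rare, so a constant factor suffices for them. We handle them in a separate part of the state, the \emph{reserve}.

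The dynamic program finds a description of all this, which we call a \emph{plan}. Section~\ref{sec:plans} defines plans. Section~\ref{sec:tours} turns any plan into a solution. Section~\ref{sec:exists} shows that a cheap plan with small states exists.

\begin{algorithm}
\caption{The approximation scheme:}
\begin{algorithmic}
\State - Round the instance and find a cheapest plan of width $\tO(\log n)$.
\State - Going up the dissection, build tours that carry some dummy loads.
\State - Going down, replace the dummy loads by clients.
\State - Serve the clients of the reserve.
\State \Return all tours.
\end{algorithmic}
\end{algorithm}

\section{A polynomial time reduction to finding a plan}\label{sec:plans}

We prove a ratio of $1+O(\eps)$. We assume that $\eps$ is small and that $n$ is large in terms of $\eps$; if not, add depots that cannot be used. We also assume $0<\OPT<\infty$, as the other cases are easy to recognize and solve.

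\subsection{Dissection, stages, and portals}

\paragraph*{Rounding the instance}
Guess a power of two $Z$ with $Z\le\OPT\le2Z$. Shrink every empty axis-parallel strip of width more than $4Z$ to width $4Z$. This does not affect solutions of cost less than $4Z$, and all points now fit in a square of side $4nZ$.

Let $\rho=\sqrt{2/3}$ and let $L=\Theta(\log n)$ be the least integer with $\sqrt3\rho^L\le n^{-4}$. Scale the square to $[0,\Delta]^2$ with $\Delta=3^Ln$, so that $\OPT=\Theta(\Delta/n)$. An amount is \emph{negligible} if it is $O(\Delta/n^2)$. At negligible cost, move every point to the center of a unit square.

\paragraph*{Dissection}
A \emph{dissection} is a complete binary tree of closed rectangles, called \emph{cells}, with root $[0,\Delta]^2$. The root has height $L$ and the leaves have height $0$. The \emph{size} $s(Q)$ of a cell is the length of its longer side. The children of $Q$ are separated by a \emph{cut}, which is perpendicular to a longer side and lies at an integer coordinate in the middle third of that side. Cells have aspect ratio at most $3$, and each cut multiplies the area by at most $2/3$. So if $Q'$ is $j$ levels below $Q$, then
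\begin{equation}\label{eq:sizes}
3^{-j}s(Q)\le s(Q')\le\sqrt3\,\rho^j s(Q).
\end{equation}
In particular, leaves have size between $n$ and $\Delta/n^4$.

\paragraph*{Stages}
Let $g_t=2^{(3/2)^t-1}$, so $g_0=1$ and $g_t=\sqrt2\,g_{t-1}^{3/2}$. Let $T$ be least with $g_{T-1}\ge\sqrt L$. Then $T=O(\log\log L)$. Put
\[
L_t=\lceil L/g_t\rceil,\quad \beta_t=\eps^2/(t+1)^2\quad(0\le t<T),\qquad L_T=1,\quad\beta_T=\eps^2 .
\]
Let $r_t$ be the least integer with $\sqrt3\rho^{r_t}\le\beta_t^2$, and let $\eta_t=\beta_t/L_{t-1}$ for $t\ge1$. Whole tours have stage $T$, their pieces have stage $T-1$, and so on down to stage $1$. We have $\sum_t\beta_t=O(\eps^2)$. For large $n$, all $r_t$ and $1/\beta_t$ are at most $L^{1/5}$, while $L_t\ge L^{1/4}/2$ for $t<T$. Finally,
\begin{equation}\label{eq:life}
L_{t-1}^2/L_t\le 6L/\sqrt{g_{t-1}}\quad(1\le t<T),\qquad L_{T-1}^2/L_T\le4L .
\end{equation}

\paragraph*{Anchors and portals}
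For $\eta>0$, let $h$ be the largest power of two with $h\le\eta s(Q)$. Let $G(Q,\eta)$ consist of the points of $Q$ each of whose coordinates is a multiple of $h$ or the coordinate of a side of $Q$. The \emph{anchors} and \emph{portals} of stage $t$ are
\[
A_t(Q)=G(Q,\beta_t/r_t),\qquad P_t(Q)=G(Q,\eta_t)\cap\partial Q .
\]
All are integer points. An anchor or portal of $Q$ is also one of every child that contains it. The ends of the cut of $Q$, and its points at multiples of $h$, lie in the grids of both children. We call them the anchors or portals \emph{of the cut}.

Write $\one_p$ for the unit vector at a point $p$. The divergence $\dv H$ of a directed multigraph $H$ is its vector of out-degrees minus in-degrees. For an integer vector $x$ on finitely many points with total $0$, let $W(x)$ be the minimum length of a multigraph of straight arcs with divergence $x$. It satisfies the triangle inequality and is computed by minimum cost flow. Whenever we write $W(x)$, we require that $x$ has total $0$.

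The next lemma is the standard encoding of a function of bounded variation.

\begin{lemma}\label{lem:round}
Let $\xi$ be a sum of $Y$ terms $\pm\one_p$ with $p\in\partial Q$. There is an integer vector $x$ on $P_t(Q)$ with the same total and $W(\xi-x)=O(\eta_t s(Q)Y)$. Apart from its total, $x$ can be written with $O(1/\eta_t+\log\log(Y+2))$ bits.
\end{lemma}
\begin{proof}
Move every term to the nearest portal. Let $F_1,\dots,F_k$ be the prefix sums around the boundary, where $k=O(1/\eta_t)$. Let $\theta$ be the least power of two with $\theta\ge\max(1,\eta_tY)$. Round $F_1,\dots,F_{k-1}$ down to multiples of $\theta$. This moves at most $\theta-1\le2\eta_tY$ units from each portal to the next, which gives the bound on $W$. The successive differences of the numbers $\lfloor F_j/\theta\rfloor$ have absolute sum at most $Y/\theta+k=O(1/\eta_t)$. Write them in unary, and write $\log\theta$ in binary.
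\end{proof}

\subsection{Configurations and plans}

\begin{definition}
A \emph{configuration} of a cell $Q$ consists of the following.
\begin{itemize}
\item A list of \emph{bundles} $(t,j,a,b,m,w)$, with stage $t\in\{1,\dots,T\}$, age $j\le r_t$, ends $a,b\in A_t(Q)$, and integers $m\ge1$ and $w\ge0$. A bundle stands for about $m$ walks from $a$ to $b$ that together serve about $w$ clients.
\item A list of \emph{flows} $(t,\Pi,x,w)$. Here $\Pi$ is a non-crossing partition of a nonempty set $U\subseteq P_t(Q)$, $x$ is an integer vector on $P_t(Q)$ with total $0$, and $w\ge0$ is an integer.
\item A \emph{supply} $z$, a nonnegative integer vector on $A_T(Q)$. It stands for vehicles that $Q$ provides to larger cells.
\item A list of \emph{reserve blocks} $(\Gamma,x)$. Here $\Gamma$ is a nonempty set of \emph{gates}, which are segments or points on the sides of $Q$, and $x$ is an integer vector on $P_1(Q)$.
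\end{itemize}
The number $w$ is the \emph{counter}. All flows, and all bundles of stage less than $T$, are \emph{soft}.
\end{definition}

A \emph{plan} consists of a dissection, a configuration for each cell, and in each cell the choices in the steps below. The configuration of the root is empty. Each step has a \emph{cost}, which pays for travel and vehicles, and a \emph{fee}, which pays for repairs up to a constant factor. Let $s=s(Q)$.

\medskip\noindent\textbf{1. Release.} Each bundle $(t,r_t,a,b,m,w)$ is replaced by a flow $(t,\{\{a',b'\}\},x,w)$. The cost is $W(m\one_a-m\one_b-x)+2d(a,a')+2d(b,b')$. The fee is $\beta_tms$.

\medskip\noindent\textbf{2. Create.} Some \emph{classes} $(t,a,b,M,w)$ are created. A class stands for $M$ pieces from $a$ to $b$. It starts a bundle $(t,0,a,b,m,w)$ with $|M-m|\le m/L$, and its fee is $\beta_tMs$. If $t=T$, we require $a=b$ and $w\le cM$.

\medskip\noindent\textbf{3. End.} A flow of stage $t$ \emph{ends} in $Q$ exactly if $L_{t-1}$ divides the height of $Q$. It then chooses a directed multigraph on $A_{t-1}(Q)$. Each arc is either \emph{empty}, or an \emph{order} for one piece of a class of stage $t-1$ created in $Q$ with the same ends. Let $H$ be this graph together with \emph{ties}: two opposite empty arcs between each $p\in U$ and its nearest anchor. Every component of $H$ with an arc must meet $U$, and every part of $\Pi$ must lie in one component. The cost is $W(x-\dv H)$ plus the length of the empty arcs. The fee is $\beta_{t-1}s$.

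Each class of stage less than $T$ must be ordered exactly $M$ times. The \emph{booked load} $B$ of an ending flow is the sum, over its orders, of the ratio $w/M$ of the ordered class. We require
\begin{equation}\label{eq:end}
w\ge(1-4\beta_{t-1})B\ \text{ for each ending flow},\qquad \textstyle\sum w=\sum B\ \text{ over all ending flows of $Q$}.
\end{equation}

\medskip\noindent\textbf{4. Split} (if $Q$ has children $Q_1,Q_2$). Each bundle and flow of a child is a successor of exactly one remaining bundle or flow of $Q$, of the same stage.
\begin{itemize}
\item The successors of a bundle are a nonempty sequence of bundles with the same $m$ and age one higher. The first starts at $a$, each next one starts where the previous one ends, and the last ends at $b$.
\item The successors of a flow are at most one flow $(t,\Pi_i,x_i,w_i)$ in each $Q_i$. Merge overlapping sets among the parts of $\Pi_1$, the parts of $\Pi_2$ and the singletons of $U$. Every resulting set must meet $U$, and every part of $\Pi$ must lie in one such set. The cost is $W(x-x_1-x_2)$.
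\item The supply costs $2W(z+\sum M\one_a-z_1-z_2)$, where the sum is over the classes of stage $T$ created in $Q$.
\item The reserve blocks of the children are divided into groups. Each group must be connected, where two blocks are adjacent if they have intersecting gates. The blocks $(\Gamma,x)$ of $Q$ correspond to distinct groups, and the gates of $\Gamma$ must lie in the union of the gates of the group. The other groups are \emph{closed}, and for them we put $x=0$. The fee of a group is $W(x-\sum x')/c$, summing over its blocks $(\Gamma',x')$.
\end{itemize}
In this step, the booked load $B$ of a bundle or flow is the sum of the counters of its successors. Bundles of stage $T$ must have $w=B$. Each soft object that is split pays a fee $s/L^2$, and we require
\begin{equation}\label{eq:split}
w\ge(1-L^{-2})B\ \text{ for each of them},\qquad \textstyle\sum w=\sum B\ \text{ over all of them}.
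\end{equation}

\medskip\noindent\textbf{5. Leaves.} In a leaf, no bundle may remain after Step 1 and no class is created. All flows end, and \eqref{eq:end} is dropped. Each reserve block chooses a number $n'$ of clients, a number $m'$ of vehicles and a number $u'\le cm'$ of places in these vehicles, such that $x$ has total $n'-u'$. Its fee is the sum of three terms: the length of its gates, the length of a minimum spanning tree on its gates, and $W(x-(n'-u')\one_o)/c$ for a fixed corner $o$.

The counters of the flows and the numbers $n'$ must add up to the number of clients in the leaf. The leaf pays, as a cost, the least value of $\sum f_i(m_i)$ at which its depots provide $\sum_a z(a)+\sum m'$ vehicles. This value is found by a knapsack recursion.

\medskip
The \emph{value} of a plan is the sum of its costs plus $\kappa$ times the sum of its fees. The absolute constant $\kappa$ is fixed in Section~\ref{sec:tours}.

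A plan has \emph{width} at most $\omega$ if all its numbers are at most $2^\omega$ and, for every cell, $\omega$ bits suffice to write its configuration, its choices and the configurations of its children. Here anchors and portals are written as indices, and the ends of gates as rationals. An integer $y2^e$ may be written as $(y,e)$, and a vector $x$ as in Lemma~\ref{lem:round}. A non-crossing partition of a subset of $k$ portals takes $O(k)$ bits. For classes of stage less than $T$ we do not write $M$, since the orders determine it.

\begin{theorem}\label{thm:sound}
A plan of value $V$ and width $\omega$ can be turned into a feasible solution of cost at most $(1+O(\eps))V$ plus a negligible amount, in time $2^{O(\omega)}n^{O(1)}$.
\end{theorem}

\begin{theorem}\label{thm:exists}
There is a plan of width $\tO(\log n)$ and value at most $(1+O(\eps))\OPT$.
\end{theorem}

\subsection{The dynamic program}

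For every integer rectangle, height and configuration of at most $\omega$ bits, we compute the least value of the part of a plan at and below that cell. We try all cuts and all strings of $\omega$ bits, check the rules, and look up the two children. Distances are computed with $O(\omega+\log n)$ bits, which makes the total error negligible.

\paragraph*{Running time}
There are $n^{O(1)}$ rectangles, so the table is filled with $2^{O(\omega)}n^{O(1)}$ operations. For $\omega=\tO(\log n)$ this is polynomial. Hence Theorem~\ref{thm:main} follows from Theorems~\ref{thm:sound} and~\ref{thm:exists}.

\section{Constructing tours from a plan}\label{sec:tours}

We prove Theorem~\ref{thm:sound}. Until the last step, clients may be served fractionally. A \emph{token} is a point with a nonnegative amount. It can be split, and it is carried by a walk through that point. The \emph{load} of a walk is the total amount it carries. A client starts as a token of amount $1$.

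\subsection{Assembling the pieces of a class}

A \emph{leg} consists of $M$ walks with a common start and a common end, inside one cell. The following lemma plays the role of the bin packing step in~\cite{S}. It holds for every $M$.

\begin{lemma}\label{lem:assemble}
Consider legs from $p_{j-1}$ to $p_j$ in cells $R_j$ of size at most $\sigma$, for $j=1,\dots,q$, with total load $M\lambda$. Let $0<\beta<1$. The legs can be rearranged into $M$ walks from $p_0$ to $p_q$ inside $\bigcup_jR_j$, each of load exactly $\lambda$, by adding length $O(M\beta\sum_js(R_j)+M\sigma/\beta)$.
\end{lemma}
\begin{proof}
To \emph{set aside} a walk of a leg means to replace it by a straight segment without load. First set aside all walks of load more than $\beta\lambda$. There are at most $M/\beta$ of them.

Now form $M$ long walks, one leg at a time. Append the heaviest walk of the leg to the lightest long walk, the second heaviest to the second lightest, and so on. The loads of two long walks never differ by more than $\beta\lambda$. So in the end each is at most $(1+\beta)\lambda$.

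If a long walk has load more than $\lambda$, set aside its parts in decreasing order of load divided by $s(R_j)$, until its load is at most $\lambda$. Without the last one, these parts carry less than a fraction $\beta$ of its load. By the choice of order, their cells have total size at most $\beta\sum_js(R_j)$. The last one adds at most $\sigma$.

Finally, list the walks that were set aside and cut the list, in at most $M$ places, into amounts that fill the long walks up to $\lambda$. A portion of a walk in $R_j$ is inserted at $p_{j-1}$ using two segments of length $O(s(R_j))$.
\end{proof}

\subsection{Constructing tours with dummy loads}\label{sec:up}

A \emph{realization of a flow} in $Q$ is a directed multigraph whose arcs are walks in $Q$, with divergence $x$ and load $w$. Each part of $\Pi$ must lie in one component, and each arc with a token must lie in a component that meets $U$. A \emph{realization of a bundle} is a sequence of legs from $a$ to $b$ with total load $w$. It has one leg for each descendant bundle that is released, inside the cell of release. The number $M$ is that of the class from which the bundle descends.

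We realize all objects from the leaves upwards. In a leaf, divide the clients according to the counters and the numbers $n'$. A flow is realized by its graph $H$, the arcs that attain $W(x-\dv H)$, and a loop from a point of $U$ to each of its clients. The loops have negligible total length. In any other cell we go through the steps backwards.

\emph{Split.} For a bundle, concatenate the legs of its successors. For a flow, take the union of its successors and the arcs that attain $W(x-x_1-x_2)$. By the rules of Step 4 this is a realization, except that its load is $B$ instead of $w$.

We then \emph{adjust} each soft object. If $B>w$, we multiply all its tokens by $1-\zeta$, where $\zeta=1-w/B$. If $B<w$, we add a \emph{dummy} token of amount $w-B$, at a point of $U$ for a flow and at $a$ for a bundle.

\emph{Create.} Apply Lemma~\ref{lem:assemble} to the bundle of each class, with $\beta=\beta_t$ and $\sigma=\beta_t^2s(Q)$. This gives $M$ pieces of load $w/M$. The added length is within a constant factor of the fees of the class and of the releases of its legs.

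\emph{End.} Replace each order in $H$ by a piece, add the arcs that attain $W(x-\dv H)$, and adjust as above.

\emph{Release.} Add the arcs that attain the $W$ term, two opposite arcs between $a$ and $a'$, and two between $b$ and $b'$. Add $|M-m|$ straight arcs between $a$ and $b$, paid by the fee, so that the divergence becomes $M\one_a-M\one_b$. Now $a$, $b$ and all tokens lie in one component, and we discard the other components. With $M$ extra arcs from $b$ to $a$ this component is Eulerian. So it splits into $M$ walks from $a$ to $b$, which form a leg.

\medskip
The pieces of stage $T$ are closed walks of load at most $c$. The arcs that attain the supply costs together form an integral flow from their base points to the supplies of the leaves. Split it into paths. Extend each closed walk back and forth along its path, and on to a vehicle in that leaf. There are at most $n^2$ vehicles, so the parts inside the leaves are negligible.

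We call the results \emph{tours}. The cell in which the class of a tour was created is its \emph{home}. Let $\Lambda$ be the total length of everything drawn so far. Then $\Lambda$ plus the depot costs is at most the costs of the plan, plus a constant times its fees, plus a negligible amount.

\subsection{Replacing the dummy loads}

The adjustments made in one step in all cells of one height form a \emph{round}. By \eqref{eq:end} and \eqref{eq:split}, the amount removed in a cell in a round equals the amount of dummy tokens added there. We undo the rounds in reverse order, that is, from the root down. The use of a basic solution follows Lenstra, Shmoys and Tardos~\cite{LST}.

\begin{lemma}\label{lem:exchange}
By adding length $O(\eps)\Lambda$ plus a constant times the fees, we can make the tours serve all clients outside the reserve, with at most $c$ clients each.
\end{lemma}
\begin{proof}
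When we come to a round, the following invariant holds.
\begin{enumerate}
\item[(i)] The tokens that existed just after this round in Section~\ref{sec:up} are completely divided among tours that visit them. Each tour holds at most $c$.
\item[(ii)] If a tour holds part of a token that was on a soft object of a cell $Q$, in this round or an earlier one, then $Q$ is a descendant of its home, at least $r_T$ levels down.
\end{enumerate}
This is true at the start. For (ii), note that a token on a soft object reaches a tour only through the release of a bundle of stage $T$.

Consider an object $o$ in a cell $Q$ that was scaled by $1-\zeta_o$ in this round. Let $\Lambda_o$ be the length of its realization. For a bundle the realization is connected. For a flow, its components with tokens become connected when we add $\partial Q$. So one walk of length $O(\Lambda_o+s(Q))$ visits all tokens of $o$. Cut it into $O(\Lambda_o/s(Q)+1)$ \emph{chunks} of length at most $s(Q)$, and put each token in one chunk.

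Give the tokens of each chunk $j$ their amounts from before the scaling. Let $h_j$ be the vector, indexed by tours, of the holdings of these tokens when scaled up in the same way. The chunk has the following \emph{options}, each with a vector of loads.
\begin{itemize}
\item \emph{Keep}. The vector is $h_j$, and this is free.
\item \emph{Give to $\tau$}, for each tour $\tau$ that holds part of a dummy token added in $Q$ in this round. The vector has the total of $h_j$ in position $\tau$. Since $\tau$ visits $Q$, this needs a detour of length at most $4s(Q)$, which we take as its price.
\end{itemize}
Give the first option weight $1-\zeta_o$. Divide the weight $\zeta_o$ over the others in proportion to the holdings of these dummy tokens. The amounts removed and added in $Q$ are equal. So if we delete the dummy tokens of the round and use these weights, every tour keeps exactly its present load.

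Consider the linear program that chooses a convex combination of options for every chunk of the round, keeps the load of every tour, and minimizes the price. Its optimum is $O(\sum_o\zeta_o(\Lambda_o+s(Q)))$. Take an optimal basic solution and make the detour of every option with positive weight. This restores (i) for the next round. It also keeps (ii), because a tour only receives tokens from a cell in which it held a dummy token.

Chunks with one positive option are paid for by the optimum. For each other chunk, fix one positive option and subtract its vector from those of the other positive options. Since the solution is basic, all these differences are linearly independent. So their matrix has a nonsingular square submatrix of full size, and a nonzero term of its determinant matches each difference to a distinct tour at which it is nonzero. That tour held a token of the chunk or a dummy token of its cell. A chunk with $k\ge2$ positive options has $k-1\ge k/2$ differences. So we can pay for these chunks by charging each tour once, an amount $O(s(Q))$ for a cell $Q$ of this height to which (ii) applies.

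It remains to sum over the rounds. There are two per height. By \eqref{eq:sizes} and (ii), a tour with home $Q_0$ is charged $O(\beta_T^2s(Q_0))$ in total, which its share of the class fee covers. The terms $\zeta_os(Q)$ are covered by the fees of Steps 3 and 4. Every segment that was drawn takes part in at most $L$ adjustments of Step 4, and in at most one adjustment of Step 3 per stage. Therefore
\[
\sum_o\zeta_o\Lambda_o\le\Bigl(1/L+4\sum_t\beta_t\Bigr)\Lambda=O(\eps)\Lambda .
\]

After the last round, the clients are divided fractionally among tours that visit them. By integrality of flows they can be assigned integrally.

For the running time, note that the amounts of all tokens of Section~\ref{sec:up} have a common denominator of polynomial length. After each round we replace the holdings by a basic solution of the transportation problem in (i), without enlarging the support. So the numbers do not grow.
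\end{proof}

\subsection{Serving the reserve}

The next lemma is tour partitioning~\cite{HR} followed by a matching, as in~\cite{LXXD,ZSX}.

\begin{lemma}\label{lem:serve}
The reserve vehicles can serve the reserve clients with total length at most a constant times the fees, plus a negligible amount.
\end{lemma}
\begin{proof}
Every block of a leaf ends up in exactly one closed group. Fix such a group. By induction, the gates and spanning trees of its leaf blocks form a connected set. Attach its clients and vehicles by segments inside their leaves, and let $K$ be the total length. The arcs that attain the $W$ terms of the group assign its clients to its vehicles, at most $c$ to each. Let $D$ be the total distance of this assignment. Up to negligible amounts, $K+D/c$ is at most the fees of the group.

Walk around the connected set and cut the clients into runs of $c$, with possibly one shorter run. The runs lie on paths of total length at most $2K$. A vehicle serves a run at the price of twice the path plus twice its distance to any client of the run. Giving each client weight $1/c$ turns the assignment into a fractional matching of the full runs to vehicles, of price at most $4K+2D/c$. So there is an integral matching of at most this price. If there is a shorter run, then some vehicle is still free, and it serves that run at price $O(K)$.
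\end{proof}

Choose $\kappa$ larger than the sum of the constants in this section. Theorem~\ref{thm:sound} follows.

\section{A cheap plan of logarithmic width}\label{sec:exists}

We prove Theorem~\ref{thm:exists}. Fix an optimal solution in which every tour $\tau$ is a polygon through its depot and at least one client. Let $\ell_\tau$ be its length and $S_\tau=\max(\ell_\tau,\Delta/n^3)$. Then $\sum_\tau S_\tau=O(\OPT)$.

Choose every cut independently and uniformly among its at least $s(Q)/4$ allowed positions. A tour is a \emph{reserve tour} if it crosses the cut of a cell of size more than $S_\tau/\eps$. Otherwise it is \emph{regular}, and its \emph{home} is the highest cell of size at most $S_\tau/\eps$ that contains it. By \eqref{eq:sizes}, a home has height at least $\log_3n\ge r_T$.

A tour meets horizontal and vertical lines with integer coordinates in at most $2\ell_\tau$ points. The sizes of the cells that contain it decrease geometrically. So it is a reserve tour with probability $O(\eps)$.

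\subsection{The reserve tours}

We keep the number of blocks small by linking nearby crossings. The charging is the one behind the patching step in~\cite{A}.

\begin{lemma}\label{lem:reserve}
The reserve tours can be described by reserve blocks that take $\tO(L)$ bits per cell and have expected total fee $O(\eps)\OPT$.
\end{lemma}
\begin{proof}
On the cut of each cell $Q$, join consecutive crossing points of reserve tours if they are at most $\eps s(Q)$ apart. Let $N$ be the union of these \emph{links} and the reserve tours. The blocks of $Q$ are the components of $N\cap Q$ that meet $\partial Q$. The gates of a block are its maximal segments on the sides of $Q$. Each side lies on one cut of an ancestor or on the boundary of the root, so there are $O(1/\eps)$ gates. Grouping the blocks of the children by components of $N\cap Q$ satisfies Step 4.

Send every reserve client along its tour to its depot. For a block, let $\xi$ be the exits minus the entries of these paths on $\partial Q$, and let $x$ be the rounding of $\xi$ by Lemma~\ref{lem:round}. In a leaf, $n'$ counts the clients of the block, $m'$ the tours that have their depot there, and $u'$ the clients of these tours. Each block takes $\tO(L)$ bits.

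There are $O(\OPT)$ points at which some tour of the solution meets a line with integer coordinate. Consider a gap of length $\gamma$ between two consecutive such points on one line. It lies in a link only if a cell of size at least $\gamma/\eps$ that contains it is cut along this line. This has probability $O(\eps/\gamma)$, by \eqref{eq:sizes}. So the links have expected length $O(\eps)\OPT$, and so does $N$. Apart from rounding errors and a negligible amount, the fees in the leaves are at most a constant times the length of $N$.

The vectors $\xi$ add up exactly, so all other fees are rounding errors. A tour carries at most $c$ clients. So a crossing point on $\partial Q$ contributes $O(\eta_1s(Q))$ to the fees. If the point first lies on the cut of $Q$, it contributes $O(\eta_1s(Q))$ over all descendants together. Each cell that contains it is cut along its line with probability at most $4/s(Q)$. So its expected contribution is $O(\eta_1L)=O(\eps)$.
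\end{proof}

\subsection{Grouping walks by load}

When walks are pooled, we need few distinct loads. We use the linear grouping of Fernandez de la Vega and Lueker~\cite{FL}, which was applied to vehicle routing in~\cite{JS,MZ}. The walks that it pushes out cannot go to new vehicles, so we give them to heavily loaded walks.

\begin{lemma}\label{lem:group}
Consider $Y$ walks from $a$ to $b$ in $Q$ with integer loads $w_1,\dots,w_Y$, and let $0<\beta\le1/2$. By adding length $O(\beta Ys(Q))$ we can turn them into pieces from $a$ to $b$ with integer loads, give each piece a \emph{label} that is at least its load, and distribute the pieces over slots $1,\dots,Y$, such that:
\begin{enumerate}
\item[(a)] there are $O(\beta^{-2})$ distinct labels;
\item[(b)] the labels in slot $j$ sum to at most $(1+3\beta)w_j$;
\item[(c)] if slot $j$ gets $k_j$ pieces, then $\sum_j|k_j-1|\le4\beta Y$.
\end{enumerate}
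\end{lemma}
\begin{proof}
Let $\bar w$ be the average load. We may assume $\bar w>0$. Let $u=\lceil\bar w/\beta\rceil$. Cut each walk with $w_j>u$ into $\lceil w_j/u\rceil$ parts with loads between $u/2$ and $u$, and extend each part to $a$ and $b$. There are at most $2\beta Y$ such parts. These parts, and the uncut walks of load at least $\beta\bar w$, stay in their own slots. Their labels are their loads rounded up to powers of $1+\beta$. The loads lie between $\max(1,\beta\bar w)$ and $u$, so this gives $O(\beta^{-2})$ labels.

Renumber so that the remaining walks are $1,\dots,k$, with $w_1\ge\dots\ge w_k$. Let $h=\lfloor\beta Y\rfloor$. For $h<j\le k$, walk $j$ goes to slot $j-h$. Its label is $w_{j'}$, where $j'\le j$ is largest with $j'\equiv1\pmod{h+1}$. Then $w_j\le w_{j'}\le w_{j-h}$, and there are at most $1/\beta+1$ such labels.

At most $h$ walks are left. Give them label $\beta\bar w$ and put them in slots with $w_j\ge\bar w/2$, at most $\lceil w_j/\bar w\rceil\le2w_j/\bar w$ in slot $j$. These slots have at least half of the total load, so there is room for $Y/2\ge h$ walks. Slot $j$ gains at most $2\beta w_j$.
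\end{proof}

\subsection{Cutting up the regular tours}

We go through the levels from the root down. The clients of the regular tours are carried by polygonal walks with vertices in $(\frac12\ZZ)^2$. Each walk is assigned to a cell that contains it.

An edge is \emph{crossed} by a cut if its ends are on different sides, where points on the cut count for the first child. To \emph{bend} a crossed edge means to route it through the nearest anchor or portal of the cut. The walks in a cell will depend only on cuts at higher levels. An edge of nonzero length $\ell$ has $\ell\ge1/2$. So it is crossed with probability $O(\ell/s(Q))$.

\paragraph*{Pieces}
In its home $Q$, a regular tour is extended by two edges to the anchor $a\in A_T(Q)$ nearest to its depot. It is now a piece of stage $T$ from $a$ to $a$. In each lower cell that contains the depot, it adds one unit of supply at the anchor nearest to the depot. By \eqref{eq:sizes} the supply cost for this tour is $O(\beta_Ts(Q))=O(\eps S_\tau)$. Pieces of lower stages are made below.

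\paragraph*{Passes}
For its first $r_t$ levels, a piece of stage $t$ is a sequence of \emph{passes}, at first only one. At a cut, bend all crossed edges of a pass through anchors of stage $t$.

We can assume that the pass changes sides at most twice at each anchor $p$, as in~\cite{A}. Indeed, its loops at $p$ may be reordered and reversed, which does not affect other anchors. Take first the loops that begin and end on the side from which the pass arrives. Then take the loops that begin and end on different sides, in alternating directions. Insert the remaining loops when the pass is on their side, or change sides for them once.

Then divide the pass, at the changes of side, into passes in the children. The \emph{route} of the piece records the cells and ends of all its passes during these $r_t$ levels. The pieces made in one cell with the same stage, ends, label and route form a \emph{class}. Pieces of stage $T$ have no label. Corresponding passes of the pieces of a class form a \emph{bundle}.

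\paragraph*{Strands}
After $r_t$ levels, extend both ends of each pass to the nearest portals of stage $t$. The passes of a bundle become the \emph{strands} of a flow. At each later cut, bend the crossed edges through portals and divide the strands at the changes of side. The parts in one child, if there are any, form the successor of the flow.

\paragraph*{Ending}
When the flows of stage $t$ end in $Q$, first extend both ends of every strand to the nearest anchors in $A_{t-1}(Q)$. For each flow, consider the graph formed by the ties and by one edge for each of these walks.

Suppose that two of its components contain portals that interleave on $\partial Q$. The walks of a component form a connected subset of $Q$ that contains its portals. So a walk of the first component meets a walk of the second. Route both through the anchor nearest to that point, and divide both there. This merges the two components. If the flow had $Y$ strands, then after at most $Y$ such steps its components induce a non-crossing partition of its portals.

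If $Q$ is a leaf, replace each walk by an empty arc. Otherwise, for each pair $(a,b)$, pool the walks from $a$ to $b$ of all these flows and apply Lemma~\ref{lem:group} with $\beta=\beta_{t-1}$. The results are the new pieces, of stage $t-1$. Each flow orders the pieces in the slots of its own walks. A slot with $k\ge2$ pieces also gets $k-1$ empty arcs from $b$ to $a$. A slot without pieces gets an empty arc from $a$ to $b$. So the divergence and the components of each flow do not change.

New pieces are made at height at least $L_{t-1}\ge r_{t-1}$, so they are released in time. Flows of stage $1$ end only in leaves, since $L_0=L$.

\subsection{The plan and its width}

\begin{lemma}\label{lem:count}
The classes of stage $t$ created in one cell give rise to at most
$K_t=\exp\exp O(\log^2(1/\beta_t))$
bundles and flows in any cell. A cell has $O(K_tL_{t-1}/L_t)$ bundles and flows of stage $t$, and $L^{1/2+o(1)}$ in total.
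\end{lemma}
\begin{proof}
At one cut, a pass is divided into at most $k=O(r_t/\beta_t)$ passes, in $k^{O(k)}$ possible ways. So a route has $k^{O(r_t)}$ passes, and there are $\exp(k^{O(r_t)})$ routes. The number of ends and labels is polynomial in $k$, and $r_t=O(\log(1/\beta_t))$. This gives the first claim.

Classes of stage $t$ are created only at heights divisible by $L_t$. Their flows end within $r_t+L_{t-1}\le2L_{t-1}$ levels. This gives the second claim. Finally, $L_{t-1}/L_t=O(\sqrt L)$, and $K_t=L^{o(1)}$ because $t=O(\log\log L)$.
\end{proof}

We now fill in the numbers. The \emph{true load} of a bundle or flow is the number of clients on its walks. For an ending flow we take it before the pooling. Let $\delta=L^{-4}$. An integer is \emph{short} if it has at most $5\lceil\log_2L\rceil$ significant bits. Rounding to a short integer has relative error at most $\delta$. The total number of edges grows by at most a constant factor per level, so all our numbers are $n^{O(1)}$. Hence a short number takes $O(\log L)$ bits, and any other takes $O(L)$.

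\emph{Multiplicities.} In each graph $H$, round up to a short integer the number of orders for each class, and the number of empty arcs for each pair of anchors. If a class has $\nu$ pieces, let $m$ be $\nu$ rounded up to a short integer. For stage $T$ let $M=\nu$. In all cases $M$ and $m$ lie in $[\nu,(1+\delta)\nu]$, so $|M-m|\le m/L$.

\emph{Flows.} Let $U$ be the set of ends of the strands. Let $x$ be the rounding, by Lemma~\ref{lem:round}, of their starts minus their ends. In the cell where a flow ends, $\Pi$ is given by the components of $H$. In higher cells, $\Pi$ is the restriction to $U$ of the merged sets of Step 4.

By induction, both ends of a strand lie in one part. Each strand of a child is part of a strand of the parent. So every merged set meets $U$, and at the release $\Pi$ has a single part. To see that $\Pi$ is non-crossing, draw the parts of $\Pi_i$ as disjoint trees through the interior of $Q_i$. The merged sets then lie on disjoint connected subsets of $Q$, so they cannot interleave.

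\emph{Counters.} A bundle of stage $T$, and the flow it turns into in Step 1, gets its true load. So $w\le cM$ for classes of stage $T$. Divide the other objects of the cell into three sets: those that end here, the new bundles, and the rest. Here a released bundle and its flow count as one object. In each set, round all true loads down to short integers, except for a largest one, which takes the difference. Each set keeps its total. It has at most $L$ members, so every counter is between $1-\delta$ and $1+L\delta$ times the true load.

True loads add up exactly in a split, so \eqref{eq:split} holds. Pooling keeps the total load, so the equation in \eqref{eq:end} holds. A class with label $\mu$ has $w/M\le(1+L\delta)\mu$. By Lemma~\ref{lem:group}(b), the booked load of an ending flow is then at most $(1+\delta)(1+L\delta)(1+3\beta_{t-1})$ times its true load. As $\beta_{t-1}\ge L^{-1/5}$, the inequality in \eqref{eq:end} follows.

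Together with the supply and Lemma~\ref{lem:reserve}, this defines a plan for every outcome of the cuts.

\begin{lemma}\label{lem:width}
The plan has width $\tO(L)$.
\end{lemma}
\begin{proof}
A cell has $\tO(1)$ counters and numbers $M$ that are written in full. These, the supply and the reserve take $\tO(L)$ bits. The lists of successors and the graphs $H$ take $L^{1/2+o(1)}$ bits, by Lemma~\ref{lem:count}. Apart from this, an object of stage $t$ takes $O(1/\eta_t+\log L)=O(L_{t-1}/\beta_t)$ bits. By Lemma~\ref{lem:count} and \eqref{eq:life}, the total is
\[
\sum_{t=1}^T O\Bigl(\frac{K_t}{\beta_t}\cdot\frac{L_{t-1}^2}{L_t}\Bigr)\le\tO(L)+O(L)\sum_{t<T}\frac{K_t}{\beta_t\sqrt{g_{t-1}}}.
\]
Now $\log(K_t/\beta_t)\le\exp O(\log^2(t/\eps))$, whereas $\log g_{t-1}$ grows like $(3/2)^t$. So the last sum is bounded by a convergent series that depends on $\eps$ only.
\end{proof}

\subsection{The value of the plan}

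\begin{lemma}\label{lem:value}
The expected value of the plan is at most $(1+O(\eps))\OPT$.
\end{lemma}
\begin{proof}
Each leaf provides as many vehicles as in the optimal solution, so the depot costs are no larger. The supply and the reserve contribute $O(\eps)\OPT$ in expectation. We charge everything else to pieces.

Fix a piece of stage $t$, made in $Q$ with length $\ell$, and condition on the cuts at higher levels. Write $\beta=\beta_t$, $r=r_t$ and $s=s(Q)$. All its strands end the same number $e<r+L_{t-1}$ of levels below $Q$. Consider its passes or strands $j$ levels below $Q$. Let $\ell_j$ be their total length. Let $Y_j$ be the sum, over these walks, of the size of their cell. Let $X_j$ be the same sum over their crossed edges. Given the higher cuts, $X_j$ has expectation $O(\ell_j)$. Each crossed edge adds at most one walk, so by \eqref{eq:sizes},
\[
Y_j\le\sqrt3\Bigl(\rho^js+\sum_{i<j}\rho^{j-i}X_i\Bigr).
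\]
Bending adds length at most $2\gamma_jX_j$, where $\gamma_j=\beta/r$ for $j<r$ and $\gamma_j=\eta_t$ afterwards. Note that $\sum_{j<e}\gamma_j\le2\beta$. At the release, all ends of passes lie on the boundaries of their cells, except possibly the two ends of the piece. So the extension to portals adds $O(\eta_tY_r+\beta^2s)$. It follows that, for all $j\le e$,
\begin{equation}\label{eq:growth}
\mathbb E\,\ell_j\le(1+O(\beta))\ell+O(\beta^2s),\qquad \mathbb E\,Y_j=O\bigl(\ell+(\rho^j+\beta^2)s\bigr).
\end{equation}

The share of the piece in the class fee is $O(\beta s)$. Its share in the costs and fees of the releases is $O(\beta Y_r+\beta^2s)$. The unrounded divergences add up exactly in a split, so Lemma~\ref{lem:round} bounds its share in the costs of the splits by $O(\eta_t\sum_{j\ge r}Y_j)$. Its share in their fees is at most $\sum_jY_j/L^2$. By \eqref{eq:growth}, all of this has expectation $O(\beta)(\ell+s)$.

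Now let $Y$ strands of stage $t$ end in a cell $R$. They give $O(Y)$ new pieces. Consider the length added to the walks, the ties, the empty arcs of the slots, the rounding of multiplicities, the $W$ terms and the fees. By Lemmas~\ref{lem:round} and~\ref{lem:group}, these total $O((\beta_{t-1}+\eta_t)Ys(R))$. The length of the strands themselves passes to the new pieces or, in a leaf, pays for the empty arcs. So at the ending our piece accounts for $\ell_e+O((\beta_{t-1}+\beta)Y_e)$.

Let $V_t$ be the total value charged to pieces of stage $t$. Let $\Phi_t$ be the sum of $\ell+C\beta_ts(Q)$ over these pieces, with $\Phi_0=0$. Here $C$ is an absolute constant, at least twice the coefficient of $\beta s$ in the bounds above. The terms $C\beta_{t-1}s(R)$ of the new pieces add $O(\beta_{t-1}Y_e)$ to the account of our piece. Using \eqref{eq:growth} with $e\ge r$, we obtain
\[
\mathbb E[V_t+\Phi_{t-1}]\le\bigl(1+O(\beta_t+\beta_{t-1})\bigr)\,\mathbb E\,\Phi_t .
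\]
Since $\sum_t\beta_t=O(\eps^2)$, induction gives $\mathbb E\sum_tV_t\le(1+O(\eps))\mathbb E\,\Phi_T$. Finally, $\Phi_T\le\sum_\tau(\ell_\tau+O(\eps S_\tau))$.
\end{proof}

Some outcome of the cuts has value at most the expectation. With Lemma~\ref{lem:width} this proves Theorem~\ref{thm:exists}, and hence Theorem~\ref{thm:main}.

\section{Generalizations}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
Let $c=n$ and place at each $a_j$ a depot with $f\equiv0$. This does not change the problem, since a closed tour from $a_j$ can be put in front of path $j$. Round the instance as before. Let $d_j=d(a_j,b_j)$ and $S_j=\max(d_j/\sqrt\eps,\Delta/n^3)$.

Pair $j$ is \emph{due} in the highest cell $Q$ that contains both its ends and either has $s(Q)\le S_j/\eps$ or has a cut that separates them. Add the size of the parent to each configuration, so that the dynamic program can tell which pairs are due. Allow classes of stage $T$ to be \emph{open}. An open class may have $a\ne b$ and uses no supply. Instead, the pieces of the open classes of $Q$ are matched to distinct pairs that are due in $Q$. A matched pair costs $d(a_j,a)+d(b,b_j)$, and every other due pair costs $d_j$. The cheapest matching is computed directly, so the width stays $\tO(\log n)$. Section~\ref{sec:tours} applies unchanged, with the paths of matched pairs counted as tours.

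It remains to find a cheap plan. If path $j$ of an optimal solution is longer than $d_j/\sqrt\eps$, close it into a tour and serve the pair by a straight segment. This adds at most $2\sqrt\eps\,\OPT$ in total. Any other path has length at most $S_j$. With probability $O(\eps)$ it crosses the cut of a cell of size more than $S_j/\eps$. In that case we close it in the same way and make it a reserve tour. Otherwise it lies in the cell in which its pair is due. There we extend it to the nearest anchors and make it a piece of an open class. Section~\ref{sec:exists} now applies, with an additional error $O(\eps)\sum_jS_j=O(\sqrt\eps)\OPT$.
\end{proof}

Theorem~\ref{thm:main} also holds if at most $k$ depots may be used, as in the location problem of G{\o}rtz and Nagarajan~\cite{GN}. One more number in each configuration counts the used depots in the cell. Splittable demands that are polynomial in $n$ are covered by placing several clients at one point.

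We do not settle the question, raised in~\cite{S}, whether the CVRP has a PTAS in every fixed dimension. Our proof uses in several places that the boundary of a cell is a curve. In dimension $d$, the analogue of Lemma~\ref{lem:round} needs about $\log^{d-1}n$ bits. We also leave open the case in which every depot has its own vehicle capacity.

\end{document}
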